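\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}

\title{Equidistribution at polynomial times in typical translation flows\\ and in horocycle flows with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove equidistribution of all orbits at polynomial times in two classical families of weakly mixing flows. First, on almost every translation surface in a stratum component, every regular orbit equidistributes along any given polynomial of degree $d\geqslant2$ smaller than the sum of the positive Kontsevich--Zorich exponents. This covers all degrees from $2$ to $(g-1)/6$ in genus $g$. Second, for each $d$ and all but finitely many topological types, almost every hyperbolic surface with cusps has the following property: every non-periodic horocycle orbit equidistributes along every non-constant real polynomial of degree at most $d$. This confirms the Margulis--Shah conjecture for these surfaces and degrees. The second result depends on the arithmetic of polynomials: it fails on every surface with cusps for arbitrarily slowly growing perturbations of the squares.
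\end{abstract}

\section{Introduction}

\subsection{Averages along polynomial times}

Let $(S_t)$ be a flow on a space $X$ preserving a probability measure $\mu$, and let $(a_n)$ be a sequence of times. The $(a_n)$-orbit of $x$ \emph{equidistributes} if
\begin{equation}\label{equi}
\frac1N\sum_{n<N}f(S_{a_n}x)\longrightarrow\int f\,d\mu\qquad\text{for all } f\in C_c(X).
\end{equation}
For integer polynomials, convergence at almost every point is a theorem of Bourgain \cite{Bo}. We are interested in \emph{every} point. Pavlov \cite{Pa} showed that unique ergodicity is not enough for this. The classical positive results, due to Weyl for rotations and Leibman \cite{Le} for nilsystems, use eigenfunctions, which weakly mixing systems do not have.

Kasprzak \cite{Kas} found the first weakly mixing systems in which all square orbits equidistribute. They are special flows over rotations, built to satisfy a very strong rigidity condition. He explains why this approach stops before degree $4$, and asks about higher degrees. Here we consider two standard families of weakly mixing flows, and impose no rigidity condition.

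The first family consists of translation flows. In genus at least two almost all of them are uniquely ergodic \cite{Mas,Ve} and weakly mixing \cite{AF}. Quantitative weak mixing gives \eqref{equi} for $a_n=n^{1+\delta}$ with small $\delta$; see \cite{BS,Au}.

The second family consists of horocycle flows on finite-area hyperbolic surfaces. Every non-periodic orbit equidistributes in continuous time \cite{DS}, and Margulis and Shah \cite{Mar,Sh} conjectured that the same holds at polynomial times. Venkatesh \cite{Ven} proved this for $n^{1+\delta}$ with small $\delta$ on compact surfaces, and the range of $\delta$ was improved in \cite{FFT}. Surfaces with cusps were treated, again for small $\delta$, by Zheng \cite{Zh} and Streck \cite{Stre}. For polynomials, Katz \cite{Kat} bounded the Hausdorff dimension of the set of exceptional points. Kanigowski and Radziwi{\l}{\l} \cite{KR} showed that on surfaces with cusps all non-periodic orbits are \emph{dense} along $n^{2-\delta}$, and Andritsch \cite{An} extended this to quotients of $\mathrm{SL}_2(\R)^2$. For primes and products of two primes see \cite{SU,FKR}.

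We know of no earlier result giving \eqref{equi} along the squares for all regular points of a weakly mixing translation flow, or for all non-periodic points of a horocycle flow with cusps.

\subsection{Main results}

Let $\mathcal H$ be a connected component of a stratum of area one translation surfaces of genus $g$. Let $1=\kappa_1>\kappa_2\geqslant\dots\geqslant\kappa_g>0$ be the positive exponents of the Kontsevich--Zorich cocycle for the Masur--Veech measure \cite{Fo}, and put
\[
\Lambda=\kappa_1+\dots+\kappa_g .
\]

\begin{thm}\label{trans}
Let $2\leqslant d<\Lambda$ be real, and let $(a_n)$ be an eventually monotone real sequence with $|a_{n+1}-a_n|\asymp n^{d-1}$. Then for almost every surface in $\mathcal H$ the vertical flow satisfies \eqref{equi}, uniformly over all points $x$ whose orbit avoids the singularities.
\end{thm}

The theorem applies to real polynomials of degree $d$ and to their integer parts. Since there are countably many integer polynomials, one set of full measure serves all of them in the given range of degrees. By the formula of Eskin, Kontsevich and Zorich \cite{EKZ} we always have $\Lambda>(g-1)/6$, and $\Lambda=g^2/(2g-1)$ for the hyperelliptic component of $\mathcal H(2g-2)$. So the squares are covered in that component from genus $4$ on, and each degree $d\geqslant 2$ is covered in all but finitely many strata.

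Now let $G=\mathrm{PSL}_2(\R)$ and $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. For a lattice $\Gamma$ the horocycle flow on $\Gamma\backslash G$ is $x\mapsto xu_t$, and $\mu$ is the Haar probability measure. Hyperbolic surfaces of genus $g$ with $s$ cusps form a Teichm\"uller space of dimension $D=6g-6+2s$, which we equip with the Lebesgue measure class.

\begin{thm}\label{horo}
Let $d\geqslant1$ and $s\geqslant1$ be integers, and assume that $D\geqslant 2^{d+6}(d+1)^4$. Then almost every hyperbolic surface $\Gamma\backslash\mathbb H$ of genus $g$ with $s$ cusps has the following property. For every non-constant real polynomial $P$ of degree at most $d$, every non-periodic $x\in\Gamma\backslash G$ and every $f\in C_c(\Gamma\backslash G)$,
\[
\lim_{N\to\infty}\frac1N\sum_{n<N}f\left(xu_{P(n)}\right)=\int f\,d\mu .
\]
\end{thm}

The exceptional set depends neither on $P$ nor on $x$. We have not tried to optimize the bound on $D$. In contrast with Theorem \ref{trans}, growth conditions on the sequence cannot suffice here.

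\begin{thm}\label{counter}
Let $\omega(n)\geqslant1$ tend to infinity. There are integers $a_n$ with $|a_n-n^2|\leqslant\omega(n)$ such that on every finite-area hyperbolic surface with cusps, the $(a_n)$-orbit fails to equidistribute for a dense $G_\delta$ set of non-periodic points.
\end{thm}

Theorems \ref{trans} and \ref{horo} are proved by the same strategy. Up to a given time there are only polynomially many essentially different starting points. It is therefore enough to show that each of them is bad for a polynomially small set of surfaces, with a large enough exponent. A small deformation $\zeta$ of the surface acts on an orbit as a time change, which moves the time $t$ by about $\zeta\cdot\gamma(t)$ for a certain rough curve $\gamma$. In Section \ref{large} we bound the set of $\zeta$ for which the sampled average is large. The bound gains a power from each direction of deformation, and it needs only weak information on the Fourier transform of $\gamma$.

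Several ingredients come from elsewhere. Section \ref{large} combines the Hal\'asz--Montgomery argument \cite{Mo} with the iteration of Pramanik and Seeger \cite{PS}, which reduces a cone to cylinders; that iteration is applied to projections along smooth curves in \cite{GGW}. Lemma \ref{EK} follows the Erd\H{o}s--Kahane argument in the form developed by Bufetov and Solomyak \cite{BS}. Lemma \ref{decay} uses the dyadic martingale of a Zygmund function, as in \cite{Mak}; for stronger anti-concentration bounds for uniformly non-degenerate martingales see \cite{GPZ}. Approximation of orbits by closed horocycles appears in \cite{SU,Stre,KR}.

\subsection{Open questions}

In both theorems the degree is bounded in terms of the topology, and no individual surface is identified. In particular the full Margulis--Shah conjecture remains open, and we say nothing about the modular surface.

\begin{question}
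Do Theorems \ref{trans} and \ref{horo} hold for all degrees on a fixed topological type?
\end{question}

\begin{question}
Do all square orbits equidistribute for almost every interval exchange transformation? Our proof for flows varies the roof function, which is not available for maps.
\end{question}

\section{Notation and facts}

\subsection{General}

We write $e(x)=e^{2\pi ix}$, and use $\ll$, $\asymp$, $O$, $o$ in the usual way. For vectors, $|w|$ is the supremum norm and $\|w\|$ is the distance to the integer lattice. For matrices, $\|A\|$ is the operator norm associated with $|\cdot|$. The \emph{spectrum} of a bounded function is the support of its distributional Fourier transform. For a centred parallelepiped $Q=S[-1,1]^k$ we put $Q^*=(S^{\top})^{-1}[-1,1]^k$.

Fix an even smooth function $\beta$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi_\lambda$ be the Fourier multiplier $\beta(\cdot/\lambda)$ on $\R$. Then $\|\Pi_\lambda F\|_\infty\ll\|F\|_\infty$ and $\|F-\Pi_\lambda F\|_\infty\ll\mathrm{Lip}(F)/\lambda$. A smooth partition of unity in the logarithm of the frequency gives the following.

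\begin{fact}\label{bands}
Let $F$ be real and bounded, $K\geqslant2$ and $\lambda_2\geqslant2\lambda_1$. Then $\Pi_{\lambda_2}F-\Pi_{\lambda_1}F$ is the real part of a sum of $O(K\log(\lambda_2/\lambda_1))$ functions $F*\Theta_\lambda$, where $\Theta_\lambda(t)=\lambda\Theta(\lambda t)$ and $\lambda_1/2\leqslant\lambda\leqslant2\lambda_2$. The kernels $\Theta$ do not depend on $F$, have spectrum in $[1,1+1/K]$, satisfy $\|\Theta\|_1\ll1$, and have Schwartz seminorms bounded in terms of $K$.
\end{fact}

We also use van der Corput's derivative test (\cite{Ti}, Theorems 5.9 and 5.13).

\begin{fact}\label{vdc}
Let $j\geqslant2$ and $J=2^{j-1}$. If $q$ is a real $C^j$ function with $|q^{(j)}|\asymp\lambda$ on an interval of length $H\geqslant1$, then the sum of $e(q(n))$ over that interval is $\ll H\lambda^{1/(2J-2)}+H^{1-2/J}\lambda^{-1/(2J-2)}$.
\end{fact}

\subsection{Special flows over interval exchanges}

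Let $\mathcal E$ be the right-continuous exchange of $m$ intervals with an irreducible permutation $\pi$ and lengths $\ell$. The intervals are labelled by letters $\alpha$. For $h\in\R_+^m$ we consider the special flow over $\mathcal E$ whose roof equals $h_\alpha$ on the interval $\alpha$, with its invariant probability measure $\mu_h$.

By Veech's construction \cite{Ve,Vi}, the vertical flow on almost every surface in $\mathcal H$ has this form, with $h$ in a subspace $H(\pi)$ of dimension $2g$. A property of the flow which holds for each relevant $\pi$ and Lebesgue almost all $(\ell,h)\in\R_+^m\times(H(\pi)\cap\R_+^m)$ holds for almost every surface in $\mathcal H$.

For a word $W$ and $w\in\R^m$, let $w(W)$ be the sum of $w_\alpha$ over the letters of $W$, with multiplicity.

\begin{fact}\label{rauzy}
For almost every $\ell$ the exchange $\mathcal E$ is minimal and uniquely ergodic, and there are words $W_{j,\alpha}$, called tiles of level $j\geqslant1$, with the following properties. Every bi-infinite itinerary is a concatenation of tiles of level $j$, and so is every tile of level $j+1$. Put $w^{(j)}=(w(W_{j,\alpha}))_\alpha$, so that $w^{(j+1)}=A_{j+1}w^{(j)}$ for a non-negative integer matrix $A_{j+1}$. Then for some $\vartheta>0$:
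\begin{enumerate}
\item[(a)] The tiles of level $j$ have length $e^{\vartheta j+o(j)}$, and the ratios of their lengths are bounded uniformly in $j$.
\item[(b)] For each $b\geqslant1$ the limit of $\frac1n\sum_{j\leqslant n,\ \|A_j\|>b}\log\|A_j\|$ exists and is finite. It tends to $0$ as $b\to\infty$.
\item[(c)] There are $e_1,\dots,e_g\in H(\pi)$ such that $|(\sum_i\zeta_ie_i)^{(j)}|=e^{o(j)}\max_i|\zeta_i|e^{\kappa_i\vartheta j}$, uniformly in $\zeta\in\R^g$.
\item[(d)] There are fixed words $v_\alpha$ and $\sigma_\alpha$ as follows. All $v_\alpha$ begin with the same letter $c$, their letter-count vectors form a basis of $\Z^m$, and every $v_\alpha c$ occurs in every $\sigma_{\alpha'}$. Each tile of level $j+1$ is a concatenation of words $W_j(\sigma_{\alpha'})$, where $W_j(\cdot)$ replaces each letter $\alpha$ by $W_{j,\alpha}$.
\end{enumerate}
\end{fact}

This is standard, and we recall how it is obtained; compare \cite{BS}. Choose a loop $q$ at $\pi$ in the Rauzy diagram whose matrix has all entries at least $2$. Let $v_\alpha$ and $\sigma_\alpha$ be the return words given by $q$ and $qq$. The matrix is unimodular, and the interval induced by $q$ lies inside the leftmost interval $c$. This gives the stated properties of these words.

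Zorich's acceleration of Rauzy induction has an ergodic invariant probability measure equivalent to Lebesgue measure, and a log-integrable cocycle \cite{Z1}. Induce it on a cylinder on which the Rauzy path begins with $qqq$, and pass to a power so that the occurrences of $qqq$ are disjoint. The tiles of level $j$ are the return words just after the first $q$ in the $j$-th occurrence. This gives (d) and the bounded ratios in (a). The rest follows from the theorems of Birkhoff and Oseledets, the exponents on $H(\pi)$ being proportional to $\pm\kappa_i$ \cite{Fo}.

\subsection{Hyperbolic surfaces with cusps}

We view elements of $G$, called frames, as M\"obius maps. Let $b(t,r)$ be the map $z\mapsto t+rz$, so that $u_t=b(t,1)$. A \emph{cusp frame} of a lattice $\Gamma$ is an element $c\in G$ such that $cu_1c^{-1}$ generates the stabilizer of $c\infty$ in $\Gamma$. The \emph{height} of a frame $y$ is
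\[
\hgt(y)=\max_{c}\ \im\left(c^{-1}y\,i\right),
\]
the maximum being over all cusp frames. The horoballs $\{z:\im c^{-1}z>1\}$ at distinct points $c\infty$ are disjoint. The height is bounded below on $\Gamma\backslash G$, its sublevel sets are compact, and its logarithm is Lipschitz.

\begin{fact}[Str\"ombergsson \cite{Stro}]\label{strom}
Let $c$ be a cusp frame, $\delta>0$, and let $f$ be bounded and continuous on $\Gamma\backslash G$. As $r\to0$, the average of $f(cb(t,r))$ over $t\in I$ tends to $\int f\,d\mu$, uniformly over intervals $I$ of length at least $r^{1/2-\delta}$.
\end{fact}

\begin{fact}[Ahlfors--Bers \cite{AB,IT}]\label{AB}
Let $\Gamma$ be a torsion-free lattice with Teichm\"uller space of dimension $D$. For $\theta$ near $0$ in $\mathbb C^D$ there are uniformly quasiconformal homeomorphisms $w_\theta$ of the Riemann sphere, with $w_0=\mathrm{id}$, such that $w_\theta(z)$ is continuous in $(\theta,z)$ and holomorphic in $\theta$, and $\Gamma_\theta=w_\theta\Gamma w_\theta^{-1}$ consists of M\"obius maps. For real $\theta$ the map $w_\theta$ preserves $\mathbb H$, and $\theta\mapsto\Gamma_\theta$ is a real-analytic chart of Teichm\"uller space.
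\end{fact}

Finally, the differentials of the lengths of closed geodesics span the cotangent space of Teichm\"uller space at every point \cite{Wo}.

\section{Large values}\label{large}

In this section $C_k$ denotes constants depending only on $k$. We begin with an inequality at a single scale.

\begin{lem}\label{step}
Let $Q\subset\R^k$ be a centred parallelepiped, $0<\tau<1$ and $p\geqslant2$. For $1\leqslant j\leqslant K$ let $m_j$ be a probability measure on $\gamma_j+Q$, and let $G_j$ be a Schwartz function with spectrum in $\gamma_j+3Q$. Put $m=\frac1K\sum m_j$, and let $v$ be the proportion of $w\in Q^*$ with $|\widehat m(w)|>\tau^2/4$. Then
\[
\Big\|\frac1K\sum_jG_j\Big\|_p^p\leqslant C_k^p\left(\tau^p+\tau^{-2k-2}v\right)\frac1K\sum_j\|G_j\|_p^p .
\]
\end{lem}

\begin{proof}
After a linear change of variables $Q=Q^*=[-1,1]^k$. Let $S(w)=\frac1K\sum e(\gamma_j\cdot w)$. Then $|S(w)|\leqslant|\widehat m(w)|+2\pi k|w|$. So $|S|\leqslant\tau^2/2$ on the cube $|w|\leqslant\tau^2/(8\pi k)$, outside a set of volume $2^kv$.

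Take $c_j\in\mathbb C$ with $\frac1K\sum|c_j|^2\leqslant1$, and let $E(w)=\frac1K\sum c_je(\gamma_j\cdot w)$, so that $|E|\leqslant1$. Let $W$ be the part of a cube of side $\tau^2/(8\pi k)$ on which $|E|>\tau$. Write $|E|=\epsilon E$ with $|\epsilon|=1$. By the Cauchy--Schwarz inequality in $j$,
\[
\tau^2|W|^2\leqslant\frac1K\sum_j\Big|\int_W\epsilon(w)e(\gamma_j\cdot w)\,dw\Big|^2\leqslant\int_W\int_W|S(w-w')|\,dw\,dw'\leqslant2^kv|W|+\frac{\tau^2}2|W|^2 .
\]
Hence $|W|\leqslant2^{k+1}\tau^{-2}v$. Fix a Schwartz function $\chi$ with $\widehat\chi=1$ on $3Q$. Summing over a tiling of $\R^k$ by such cubes gives
\begin{equation}\label{HM}
\int|\chi|\,|E|^p\leqslant C_k\left(\tau^p+\tau^{-2k-2}v\right).
\end{equation}

Now put $E_x(w)=\frac1K\sum G_j(x)e(\gamma_j\cdot w)$. By the assumption on the spectra,
\[
\frac1K\sum_jG_j(x)=\int\chi(w)E_{x-w}(w)\,dw .
\]
By H\"older's inequality the left side of the lemma is at most $\|\chi\|_1^{p-1}\iint|\chi(w)||E_x(w)|^p\,dw\,dx$. Apply \eqref{HM} for each $x$, and use $(\frac1K\sum|G_j(x)|^2)^{p/2}\leqslant\frac1K\sum|G_j(x)|^p$.
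\end{proof}

We iterate this over the $K$-adic subintervals of $[0,1)$. An interval of level $i$ has length $K^{-i}$ and $K$ children, and $t_I$ denotes the left endpoint of $I$.

\begin{prop}\label{tree}
Let $K\geqslant2$ and $M\geqslant1$ be integers, $0<\tau<1$ and $p\geqslant2$. Let $\gamma:[0,1]\to\R^k$ be continuous, and let $B\subset\R\times\R^k$ be a centred box. Assume that for each interval $I$ of level less than $M$ we have a centred parallelepiped $Q_I\subset\R^k$ such that
\begin{enumerate}
\item[(i)] $\gamma(t)-\gamma(t')\in Q_I$ when $t,t'$ lie in the same child of $I$;
\item[(ii)] $\gamma(t)-\gamma(t')\in K\,Q_I$ when $t,t'\in I$;
\item[(iii)] $x'-x_0\gamma(t_I)\in Q_I$ for all $(x_0,x')\in B^*$.
\end{enumerate}
Let $v_I$ be the proportion of $w\in Q_I^*$ with $|\int_Ie(w\cdot\gamma(t))\,dt|>\tau^2|I|/4$, and put
\[
\rho_I=\min\left(1,\ C_k^p(\tau^p+\tau^{-2k-2}v_I)\right).
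\]
Let $\nu$ be a finitely supported measure on $[0,1)$ with $\nu(J)\leqslant|J|$ for all $J$ of level $M$. Let $F_t:\R\to\mathbb C$ be functions bounded by $1$ with spectrum in $[1,1+1/K]$, and put
\[
\Phi(\xi_0,\xi')=\int F_t\left(\xi_0+\xi'\cdot\gamma(t)\right)d\nu(t).
\]
Then
\[
\frac1{|B|}\int_B|\Phi|^p\leqslant C_k^p\max_{t\in\operatorname{supp}\nu}\ \prod_{I\ni t}\rho_I ,
\]
where the product is over the intervals of level less than $M$.
\end{prop}

\begin{proof}
Take a Schwartz function $\chi_B$ with spectrum in $B^*$, with $|\chi_B|\geqslant1$ on $B$ and $\|\chi_B\|_p^p\leqslant C_k^p|B|$. Put
\[
\Phi_I(\xi)=\frac{\chi_B(\xi)}{|I|}\int_IF_t\left(\xi_0+\xi'\cdot\gamma(t)\right)d\nu(t).
\]
Then $\Phi_I$ is the average of $\Phi_J$ over the children $J$ of $I$.

Fix $I$, substitute $\xi_0=\tilde\xi_0-\xi'\cdot\gamma(t_I)$, and fix $\tilde\xi_0$. As a function of $\xi'$, each $\Phi_J$ has spectrum in the closure of the set of points
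\[
\lambda\left(\gamma(t)-\gamma(t_I)\right)+x'-x_0\gamma(t_I),\qquad t\in J,\quad1\leqslant\lambda\leqslant1+1/K,\quad(x_0,x')\in B^* .
\]
By (i)--(iii) this set lies in $\gamma(t_J)-\gamma(t_I)+3Q_I$. Apply Lemma \ref{step}, taking for $m_J$ the image of the uniform measure on $J$ under $\gamma-\gamma(t_I)$, and integrate in $\tilde\xi_0$. Together with Jensen's inequality this gives
\[
\|\Phi_I\|_p^p\leqslant\rho_I\cdot\frac1K\sum_J\|\Phi_J\|_p^p .
\]
Iterate down to level $M$. At that level $|\Phi_J|\leqslant|\chi_B|$, and $\Phi_J=0$ unless $J$ meets the support of $\nu$.
\end{proof}

\section{Translation flows}

Throughout this section $\ell$ is fixed as in Fact \ref{rauzy}. We identify $\zeta\in\R^g$ with $\sum\zeta_ie_i\in\R^m$, and fix a compact set of roofs
\[
\mathcal K=\{h_*+\zeta:|\zeta|\leqslant r_*\}\subset\R_+^m .
\]
By Fubini's theorem it is enough to prove the conclusion of Theorem \ref{trans} for almost every $h\in\mathcal K$. Implied constants may depend on $\ell$ and $\mathcal K$.

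\subsection{Twisted integrals}

Consider an orbit of the flow with roof $h\in\mathcal K$, and let $\alpha(t)$ be its letter at time $t$. Define $C=(C_1,\dots,C_g)$ by
\[
C_i(t)=\int_0^t\frac{(e_i)_{\alpha(t')}}{h_{\alpha(t')}}\,dt' .
\]
While the orbit runs through a word $W$, the function $w\cdot C$ increases by $w(W)$.

A finite piece of an itinerary splits into $O(1)$ letters and at most $2\|A_{j+1}\|$ tiles of each level $j$, and $\|A_j\|=e^{o(j)}$ by (b). So (a) and (c) give Zorich's bound \cite{Z2}: for every $\epsilon>0$,
\begin{equation}\label{dev}
|C_i(t)-C_i(t')|\ll_\epsilon(1+|t-t'|)^{\kappa_i+\epsilon}.
\end{equation}

For $w\in\R^g$ let $M_j(w)$ be the largest absolute value of the time average of $e(w\cdot C(t))$ over a tile of level $j$.

\begin{lem}\label{contract}
There is $c_1>0$ such that $M_{j+1}(w)\leqslant\left(1-c_1\|w^{(j)}\|^2\right)M_j(w)$.
\end{lem}

\begin{proof}
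The letter-count vectors of the $v_\alpha$ form a basis of $\Z^m$, so $\|w^{(j)}(v_\alpha)\|\gg\|w^{(j)}\|$ for some $\alpha$. Each word $W_j(\sigma_{\alpha'})$ consists of boundedly many tiles of level $j$, of comparable durations. It contains $W_j(v_\alpha c)$, which begins and ends with the tile $W_{j,c}$. The integrals over these two copies differ by the factor $e(w^{(j)}(v_\alpha))$. Since $|1+e(x)|\leqslant2-\|x\|^2$, the average over $W_j(\sigma_{\alpha'})$ satisfies the claimed bound. Tiles of level $j+1$ are concatenations of such words.
\end{proof}

\begin{lem}\label{EK}
For every small $\eta>0$ there is $\delta\in(0,\eta/2)$ with the following property. Let $\epsilon_0>0$, let $y$ be large in terms of $\eta$ and $\epsilon_0$, and let $y^{\epsilon_0}\leqslant K\leqslant y^{1/2}$. For any orbit and any time interval $I$ of length $y$, the set of $w\in\R^g$ with
\[
|w_i|\leqslant K^{-\eta}(K/y)^{\kappa_i}\quad(1\leqslant i\leqslant g)\qquad\text{and}\qquad\Big|\frac1y\int_Ie(w\cdot C(t))\,dt\Big|>K^{-\delta}
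\]
has volume at most $K^{O(\eta)}y^{-\Lambda}$. The constant in $O(\eta)$ does not depend on $\eta$ or $\epsilon_0$.
\end{lem}

It will matter that $\delta$ does not depend on $\epsilon_0$.

\begin{proof}
Let $n_0=\lfloor\vartheta^{-1}\log(y/K)\rfloor$ and $n_1=\lfloor\vartheta^{-1}\log(yK^{-\eta})\rfloor$, so that $n_1-n_0\asymp\log K$. Take $w$ in the set, and let $N_j\in\Z^m$ be a nearest integer vector to $w^{(j)}$. By (c) we have $N_{n_0}=0$.

The interval $I$ consists of tiles of level $n_1$ and two ends of length at most $yK^{-\eta+o(1)}$. Hence $M_{n_1}(w)\geqslant K^{-\delta}/2$, and Lemma \ref{contract} gives
\begin{equation}\label{few}
\sum_{n_0\leqslant j\leqslant n_1}\|w^{(j)}\|^2\ll\delta\log K+1 .
\end{equation}

We count the possible sequences $(N_j)$. We have
\[
|N_j-A_jN_{j-1}|\leqslant\|A_j\|\,\|w^{(j-1)}\|+\|w^{(j)}\| ,
\]
so given $N_{j-1}$ there are at most $(3\|A_j\|)^m$ choices of $N_j$. Fix $b\geqslant3$ for which the limit in (b) is less than $\eta$. Since $n_1\ll_{\epsilon_0}\log K$, for large $y$ the indices $j\in(n_0,n_1]$ with $\|A_j\|>b$ contribute $K^{O(\eta)}$ choices in total.

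For any other index, $N_j=A_jN_{j-1}$ unless $\|w^{(j-1)}\|$ or $\|w^{(j)}\|$ exceeds $1/(4b)$. By \eqref{few} this happens for $O(b^2(\delta\log K+1))$ indices. If $\delta$ is small in terms of $b$ and $\eta$, there are at most $K^\eta$ ways to choose these indices together with the corresponding vectors $N_j$.

Thus $N_{n_1}$ takes $K^{O(\eta)}$ values. By (c), two vectors $w,w'$ with the same $N_{n_1}$ satisfy $|w_i-w_i'|\leqslant y^{-\kappa_i}K^{2\eta}$ for all $i$. The lemma follows.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{trans}]
We use test functions of the following form. Fix a finite word $W$ with first letter $\alpha$, and a real $\psi\in C_c^1(0,1)$. At the point of height $t$ over $x$, let $f=\psi(t/h_\alpha)$ if the itinerary of $x$ begins with $W$, and $f=0$ otherwise. Uniform convergence for a countable family of such functions implies the theorem, because cylinders shrink to points and the sides of the rectangles have measure zero.

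Fix $f$ and $\eps>0$. Let $\mathcal N$ be the set of integers in $[N,(1+\eps)N)$. We will show that for some $c>0$ the set of $h\in\mathcal K$ with
\begin{equation}\label{badh}
\sup_x\Big|\frac1{|\mathcal N|}\sum_{n\in\mathcal N}f(S_{a_n}x)-\mu_h(f)\Big|>5\eps
\end{equation}
has measure $O(N^{-c})$. The theorem then follows from the Borel--Cantelli lemma along $N=(1+\eps)^i$, on letting $\eps\to0$. From now on constants may depend on $f$, $\eps$ and $(a_n)$, except those in the exponents $O(\eta)$.

\medskip\noindent\emph{Reduction to finitely many orbits.} Moving $x$ along its orbit, we may assume that the times $a_n$, $n\in\mathcal N$, lie in $[0,T)$ with $T\asymp N^d$. The points with a given itinerary of length $n$ form a half-open interval. Its left endpoint is mapped by some $\mathcal E^j$, $0\leqslant j<n$, to the left endpoint of one of the $m$ exchanged intervals. So every finite itinerary occurs, near time zero, along the orbit of one of these $m$ points.

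Fix one of these orbits, and let $F_h(t)$ be the value of $f$ at time $t$ along it. It suffices to treat
\[
\Delta(h,u)=\frac1{|\mathcal N|}\sum_{n\in\mathcal N}F_h(u+a_n)-\mu_h(f),\qquad|u|\ll T .
\]
This function is $O(1)$-Lipschitz in $u$. We will prove that for each small $\eta>0$ the set of pairs $(h,u)$ with $|u|\ll T$ and $|\Delta(h,u)|>4\eps$ has measure
\begin{equation}\label{goal}
\ll T\,N^{-\Lambda+O(\eta)} .
\end{equation}
By the Lipschitz property the same bound then holds for the set \eqref{badh}. Since $T\asymp N^d$ and $d<\Lambda$, this is what we need.

\medskip\noindent\emph{Linearization.} Put $R=N^{1-\eta}$. Cover the set of pairs $(h,u)$ by boxes
\[
h=h_0+\zeta,\quad u=u_0+\xi_0,\qquad|\zeta_i|\leqslant(R/T)^{\kappa_i},\quad|\xi_0|\leqslant R,
\]
with $h_0\in\mathcal K$ and total volume $O(T)$. Fix one box, and let $C$ be defined using $h_0$. The map $t'\mapsto t'+\zeta\cdot C(t')$ is exactly the time change between the two flows, so
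\[
F_h\left(t'+\zeta\cdot C(t')\right)=F_{h_0}(t').
\]
Let $t=u_0+a_n$, and solve $t'+\zeta\cdot C(t')=t+\xi_0$. By \eqref{dev} we have $|t'-t|\leqslant RT^{o(1)}$. Applying \eqref{dev} again,
\[
|\zeta\cdot(C(t')-C(t))|\leqslant T^{o(1)}\sum_i(R^2/T)^{\kappa_i}=o(1),
\]
because $d\geqslant2$. Also $\mu_h(f)=\mu_{h_0}(f)+o(1)$.

By unique ergodicity and the Lipschitz bound, there are constants $\lambda_1<\lambda_2$, independent of $N$ and $h_0$, such that $F_{h_0}-\mu_{h_0}(f)$ is within $2\eps$ of $\widetilde F=\Pi_{\lambda_2}F_{h_0}-\Pi_{\lambda_1}F_{h_0}$. So for large $N$ the inequality $|\Delta|>4\eps$ implies $|\Psi(\xi_0,\zeta)|>\eps$, where
\[
\Psi(\xi_0,\zeta)=\frac1{|\mathcal N|}\sum_{n\in\mathcal N}\widetilde F\big(u_0+a_n+\xi_0+\zeta\cdot\gamma(a_n/T)\big),\qquad\gamma(t)=-C(u_0+Tt).
\]

\medskip\noindent\emph{Large values.} We choose the parameters in the following order. Take $\delta$ from Lemma \ref{EK} and put $p=2\Lambda/\delta$. Take $\epsilon_0>0$ so small that $\epsilon_0d(p+\Lambda)\leqslant\eta$. Put $K=\lceil T^{\epsilon_0}\rceil$ and $\tau=2K^{-\delta/2}$, and let $M$ be maximal with $K^M\leqslant R$.

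By Fact \ref{bands}, $\Psi$ is the real part of a sum of $O(K)$ terms. Each has the form $O(1)\cdot\Phi(\lambda\xi_0,\lambda\zeta)$, with $\lambda\asymp1$ and $\Phi$ as in Proposition \ref{tree}. Here $\nu$ is a constant multiple of the uniform measure on the points $a_n/T$. These points are $\gg1/N$ apart, so the assumption on $\nu$ holds.

We apply the proposition with $k=g$ and with $B$ a fixed large dilate of our box. For an interval $I$ of level less than $M$, put $y=T|I|$, so that $y\geqslant KT/R$, and let
\[
Q_I=\left\{x\in\R^g:|x_i|\leqslant K^\eta(y/K)^{\kappa_i}\right\}.
\]
Since $K^\eta$ is a fixed power of $T$ and $\kappa_i\leqslant1$, conditions (i) and (ii) follow from \eqref{dev}. Condition (iii) holds because the $i$-th coordinate of the vector in question is
\[
\ll(T/R)^{\kappa_i}+R^{-1}T^{\kappa_i+o(1)}\leqslant T^{o(1)}(y/K)^{\kappa_i}.
\]
Lemma \ref{EK} gives $v_I\leqslant K^{-\Lambda+O(\eta)}$. As $\tau^p\ll K^{-\Lambda}$ and $\delta<\eta$, we get $\rho_I\leqslant K^{-\Lambda+O(\eta)}$ for large $N$.

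Therefore the mean of $|\Psi|^p$ over the box is
\[
\ll K^p\cdot K^{M(-\Lambda+O(\eta))}\ll K^{p+\Lambda}R^{-\Lambda+O(\eta)}\ll N^{-\Lambda+O(\eta)} .
\]
Chebyshev's inequality and summation over the boxes give \eqref{goal}.
\end{proof}

\section{Horocycle flows}

Fix a lattice $\Gamma$ of the type considered in Theorem \ref{horo}, and a small closed cube $\B\subset\R^D$ centred at $0$ in the chart of Fact \ref{AB}. Countably many such cubes cover Teichm\"uller space, so it is enough to treat almost every $\theta\in\B$. Implied constants may depend on $\Gamma$ and $\B$.

\subsection{Deformations}

Let $\theta\in\B$, let $\zeta\in\mathbb C^D$ be small, and put $W=w_{\theta+\zeta}\circ w_\theta^{-1}$. For a frame $y\in G$ let $y_\zeta$ be the M\"obius map which agrees with $W\circ y$ at $0,1,\infty$. Define
\[
\varphi_{y,\zeta}=y_\zeta^{-1}\circ W\circ y,\qquad V_y(t)=\nabla_\zeta\,\varphi_{y,\zeta}(t)\big|_{\zeta=0}\in\R^D\quad(t\in\R).
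\]
We suppress $\theta$ from the notation. Both objects depend only on $\Gamma_\theta y$, and they are continuous in all variables. For real $\zeta$ we have $y_\zeta\in G$, the map $\varphi_{y,\zeta}$ is an increasing homeomorphism of $\R$, and $y\mapsto y_\zeta$ induces a homeomorphism $\Gamma_\theta\backslash G\to\Gamma_{\theta+\zeta}\backslash G$.

The maps $\varphi_{y,\zeta}$ are uniformly quasiconformal and fix $0,1,\infty$, so they lie in a compact family of homeomorphisms. By Cauchy's estimates, uniformly in $\theta$ and $y$,
\begin{equation}\label{taylor}
\varphi_{y,\zeta}(t)=t+\zeta\cdot V_y(t)+O(|\zeta|^2),\qquad V_y(t)=O(1)\qquad(|t|\leqslant3).
\end{equation}
From now on $\zeta$ is real.

\begin{lem}\label{self}
Write $\varphi=\varphi_{y,\zeta}$. For $t,z\in\R$ and $r>0$ we have
\begin{gather}
(yb(t,r))_\zeta=y_\zeta\,b\big(\varphi(t),\varphi(t+r)-\varphi(t)\big),\label{frames}\\
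V_y(t+rz)=V_y(t)+z\big(V_y(t+r)-V_y(t)\big)+rV_{yb(t,r)}(z).\label{selfsim}
\end{gather}
For $|t|\leqslant2$, $0<r\leqslant1$ and small $\zeta$ we have
\begin{equation}\label{modulus}
|V_y(t+r)-V_y(t)|\ll r\log\frac2r,\qquad\varphi(t+r)-\varphi(t)=r\exp O\Big(|\zeta|\log\frac2r\Big).
\end{equation}
\end{lem}

\begin{proof}
The two sides of \eqref{frames} agree at $0,1,\infty$. It follows that
\[
\varphi_{yb(t,r),\zeta}(z)=\frac{\varphi(t+rz)-\varphi(t)}{\varphi(t+r)-\varphi(t)},
\]
and differentiating at $\zeta=0$ gives \eqref{selfsim}. Use these identities with $z\in[1/2,1]$. By \eqref{taylor}, replacing $r$ by $rz$ changes the slope of $V_y$ over $[t,t+r]$ by $O(1)$, and multiplies the slope of $\varphi$ by $1+O(|\zeta|)$. Starting from $r=1$ and iterating gives \eqref{modulus}.
\end{proof}

We record three further consequences of the definitions.

First, $\hgt(y)$ is large exactly when $y^{-1}\Gamma_\theta y$ contains a parabolic element close to the identity. The map $\varphi_{y,\zeta}$ conjugates this group to $y_\zeta^{-1}\Gamma_{\theta+\zeta}y_\zeta$, and it lies in a compact family. So a bound on either of $\hgt(y)$ and $\hgt(y_\zeta)$ gives a bound on the other. In particular, the pairs $(\theta,\Gamma_\theta y)$ with $\theta\in\B$ and $\hgt(y)\leqslant Y$ lie in a compact set.

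Second, let $y$ be a cusp frame of $\Gamma_\theta$. Then $y_\zeta$ is a cusp frame of $\Gamma_{\theta+\zeta}$, and $\varphi_{y,\zeta}(t+1)=\varphi_{y,\zeta}(t)+1$. So $V_y$ is periodic, and \eqref{taylor} and \eqref{modulus} hold for all $t$. For each cusp of $\Gamma$ we fix a cusp frame, and write $c_\theta$ for its deformation to $\Gamma_\theta$.

Third, for $\psi\in C^1_c(G)$ put $\psi^\theta(y)=\sum_{\gamma\in\Gamma_\theta}\psi(\gamma y)$. These functions are uniformly bounded and uniformly Lipschitz for a left-invariant metric, and
\begin{equation}\label{poincare}
\psi^{\theta+\zeta}(y_\zeta)=\psi^\theta(y)+O_\psi(|\zeta|)\qquad(y\in G).
\end{equation}
Indeed, both values vanish unless $y$ has bounded height, so we may take $y$ in a fixed compact set. Only finitely many elements of $\Gamma$ then contribute, because the action of $\Gamma$ on the pairs $(\theta,y)$ is topologically conjugate to a product action. These elements and $y_\zeta$ depend smoothly on $\zeta$.

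\subsection{Fourier decay}

For an interval $I$ with left endpoint $t_I$ we write $y_I=yb(t_I,|I|)$, and we let $\mathbf v_I\in\R^D$ be the slope of $V_y$ over $I$.

\begin{lem}\label{nondiv}
Let $Y_1\geqslant\max(1,\hgt(y))$ and $Y\geqslant2$. For $r\leqslant1/(2Y_1)$, the set of $t\in[0,1]$ with $\hgt(yb(t,r))>Y$ has measure $O(Y^{-1/2})$, with an absolute constant.
\end{lem}

\begin{proof}
Move the disjoint horoballs by $y^{-1}$; we are then looking at the segment $[0,1]+ir$. A horoball at $\infty$ gives height at most $Y_1r<Y$ on it. A horoball of diameter $\delta$ tangent to $\R$ at $x$ gives the height $\delta\im z/|z-x|^2$ at $z$.

Suppose this height exceeds $Y$ somewhere on the segment. Then $\delta\geqslant2r$, and it exceeds $Y$ only where $|t-x|\leqslant\sqrt{r\delta/Y}$. The height at $i$ is at most $Y_1$, so $\delta\leqslant Y_1(1+x^2)\leqslant Y_1(3+r\delta)$, which gives $r\delta\leqslant3$. The horoball itself therefore meets the line $\R+ir$ in a chord of length at least $\sqrt{2r\delta}$ contained in $[-4,5]+ir$. These chords are disjoint, so $\sum\sqrt{r\delta}\ll1$, and the lemma follows.
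\end{proof}

The heights of $y_I$ and of $yb(t,|I|)$ for $t\in I$ are comparable. So the same bound holds for the proportion of intervals $I$ with $\hgt(y_I)>Y$ in a partition of $[0,1]$ into intervals of length $r$.

\begin{lem}\label{nondeg}
For every frame $y$ and every non-zero $\omega\in\R^D$, the function $\omega\cdot V_y$ does not vanish identically on $[0,1]$.
\end{lem}

\begin{proof}
Suppose it does. Every hyperbolic conjugacy class of $y^{-1}\Gamma_\theta y$ contains an element $\gamma$ with both fixed points in $(0,1)$. Take $t$ between them. The multiplier of $\gamma$ is a cross-ratio of the two fixed points, $t$ and $\gamma t$. The multiplier of the deformed element is the same cross-ratio of the images of these four points under $\varphi_{y,\zeta}$. So the length of every closed geodesic has zero derivative in the direction $\omega$, and $\omega=0$.
\end{proof}

\begin{lem}\label{decay}
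For every $Y$, uniformly in $\theta\in\B$ and in frames $y$ with $\hgt(y)\leqslant Y$,
\[
\int_0^1e\big(w_0t+w'\cdot V_y(t)\big)\,dt\longrightarrow0\qquad\text{as }|(w_0,w')|\to\infty .
\]
\end{lem}

\begin{proof}
Let $|\omega|=1$ and $Z_0\in\R$. Put $Z_n(t)=Z_0+\omega\cdot\mathbf v_I$, where $I$ is the dyadic interval of length $2^{-n}$ containing $t$. With respect to Lebesgue measure on $[0,1)$ this is a martingale. By \eqref{selfsim} its increments $\pm2\omega\cdot V_{y_I}(1/2)$ are bounded. Conditioned on a dyadic interval $I$, it continues as a martingale of the same kind for the frame $y_I$.

Fix $A>0$. Let $q(n,Y)$ be the supremum of $\mathbb P(|Z_n|\leqslant A)$ over $\theta$, $\omega$, $Z_0$ and frames of height at most $Y$. We claim that
\[
q_\infty:=\sup_Y\limsup_{n\to\infty}q(n,Y)=0 .
\]

By Lemma \ref{nondiv} there is an absolute $Y_0$ such that, for all $n$ large in terms of $Y$, at least half of the dyadic intervals of level $n$ have $\hgt(y_I)\leqslant Y_0$. By Lemma \ref{nondeg} and compactness, there is $n_0$ such that from any frame of height at most $Y_0$ the variance accumulated in $n_0$ steps is bounded below. Hence
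\[
\mathbb EZ_n^2\geqslant Z_0^2+c_2n
\]
for $n$ large in terms of $Y$, with $c_2>0$ independent of $Y$. Also $\mathbb EZ_n^4\ll Z_0^4+n^2$ by Azuma's inequality. The Paley--Zygmund inequality gives $\mathbb P(Z_n^2\geqslant c_2n/2)\geqslant c_3$, with $c_3>0$ independent of $Y$.

Fix large $l$ and $Y'$, write $n=n'+n''$ with $n''=\lfloor n/l\rfloor$, and condition on the first $n'$ steps. If $Z_{n'}^2\geqslant c_2n'/2$, then by Chebyshev's inequality the conditional probability of $|Z_n|\leqslant A$ is $O(1/l)$ for large $n$. Otherwise it is at most $q(n'',Y')$, unless the current frame has height greater than $Y'$. The last event has probability $O(Y'^{-1/2})$. Therefore
\[
q_\infty\leqslant(1-c_3)q_\infty+O(1/l)+O(Y'^{-1/2}),
\]
which proves the claim.

By \eqref{selfsim}, the average of $e(w_0t+w'\cdot V_y(t))$ over an interval $I$ of length $r$ is
\[
\ll\min\Big(1,\frac1{r|w_0+w'\cdot\mathbf v_I|}\Big)+r|w'| .
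\]
Let $\eps>0$. If $|w'|$ is large, choose $r=2^{-n}$ with $\eps/2<r|w'|\leqslant\eps$, and take $\omega=w'/|w'|$ and $Z_0=w_0/|w'|$. The integral is then $\ll\eps+\mathbb P(|Z_n|\leqslant\eps^{-2})$, which is $O(\eps)$ once $|w'|$ exceeds a constant depending on $\eps$ and $Y$. If $|w'|$ is below that constant, fix $r$ with $r|w'|\leqslant\eps$. The slopes $\mathbf v_I$ are then bounded, and the integral is $O(\eps)$ for large $|w_0|$.
\end{proof}

\subsection{Measures on closed horocycles}

Fix a cusp and a real $\psi\in C_c^1(G)$. For $L\geqslant1$ put
\[
F^\theta_L(t)=\psi^\theta\big(c_\theta\,b(t,1/L)\big).
\]
This is the restriction of $\psi^\theta$ to a closed horocycle of length $L$. It is $1$-periodic, bounded and $O(L)$-Lipschitz. We call a probability measure on $\R/\Z$ \emph{$(R,C_0)$-spread} if it gives mass at most $C_0/R$ to each arc of length $1/R$.

\begin{prop}\label{closed}
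Let $0<a\leqslant1/16$, $C_0\geqslant1$ and $\eps>0$. For all large $L$ and every finitely supported $(L^a,C_0)$-spread measure $\nu$, the set of $\theta\in\B$ with
\[
\Big|\int\left(F_L^\theta-\Pi_{L^{1/3}}F_L^\theta\right)d\nu\Big|>\eps
\]
has measure at most $L^{-a(D-1)+1/2}$.
\end{prop}

\begin{proof}
Put $R=L^a$ and $k=D+1$, and let $\eta>0$ be small in terms of $D$. We will choose constants $Y$, $\tau$, $K$, $p$ in this order, independently of $L$ and $\nu$. Let $M$ be maximal with $K^M\leqslant R/\log^2R$. Cover $\B$ by $O(R^{2D})$ cubes of side $R^{-2}$. We fix one of them, and a point $\theta_*\in\B$ in it.

\medskip\noindent\emph{Removing excursions into the cusps.} Call a $K$-adic interval $I$ \emph{low} if $\hgt((c_{\theta_*})_I)\leqslant Y$. A cusp frame has height $1$. So by Lemma \ref{nondiv}, at each level the proportion of intervals which are not low is $O(Y^{-1/2})$, whatever $K$ is.

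Consider the intervals of level $M$ having more than $\eta M$ ancestors which are not low. By Markov's inequality their union has Lebesgue measure $O(\eta^{-1}Y^{-1/2})$. Since $\nu$ is spread, it has $\nu$-measure $O(C_0\eta^{-1}Y^{-1/2})$. Let $\nu'$ be the restriction of $\nu$ to the complement. We choose $Y$ so that replacing $\nu$ by $\nu'$ changes the integral in the proposition by at most $\eps/2$.

Let $\theta_0$ be another point of $\B$ in the same cube. By \eqref{taylor}, \eqref{frames} and \eqref{modulus}, for $|I|\geqslant1/R$ the frame $(c_{\theta_0})_I$ is at bounded distance from the deformation of $(c_{\theta_*})_I$. So for low $I$ it has height at most some $Y'$ depending only on $Y$.

\medskip\noindent\emph{Linearization.} We have $F_L^\theta=\Pi_{L^2}F_L^\theta+O(1/L)$. By Fact \ref{bands}, if $\theta$ is in the set under consideration and $L$ is large, then
\begin{equation}\label{oneband}
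\Big|\int F_L^\theta*\Theta_\lambda\,d\nu'\Big|>2(\log L)^{-2}
\end{equation}
for one of $O(K\log L)$ kernels, with $L^{1/3}/2\leqslant\lambda\leqslant2L^2$. Fix this kernel. Cover our cube by smaller cubes $\theta=\theta_0+\zeta$, $|\zeta|\leqslant R/\lambda$, of total volume $O(R^{-2D})$, with centres $\theta_0$ as above. This is possible because $R/\lambda\leqslant R^{-2}$.

Write $\varphi$ and $V$ for the functions attached to $c_{\theta_0}$. By \eqref{frames}, \eqref{modulus} and \eqref{poincare},
\[
F_L^\theta(\varphi(t'))=F_L^{\theta_0}(t')+O(|\zeta|\log L).
\]
By \eqref{modulus}, $\varphi$ changes the length of each interval of length $L^{-3}$ by a factor $1+O(|\zeta|\log L)$. Comparing Riemann sums over such intervals and over their images, we obtain
\[
F_L^\theta*\Theta_\lambda(t)=\int F_L^{\theta_0}(t')\,\Theta_\lambda\big(t-\varphi(t')\big)\,dt'+O\big(|\zeta|\log L+1/L\big).
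\]
We now replace $\varphi(t')$ by $t'+\zeta\cdot V(t)$. Both differ from $t'$ by $O(R/\lambda)$. So outside a range $|t'-t|\ll R/\lambda$ both integrals are $O(1/R)$, by the decay of $\Theta$. Inside this range, \eqref{taylor} and \eqref{modulus} give
\[
\varphi(t')=t'+\zeta\cdot V(t)+O\big((R/\lambda)^2\log L\big).
\]
Since $\Theta_\lambda$ is $O(\lambda^2)$-Lipschitz, the replacement costs $O(R^3\lambda^{-1}\log L)=O(1/R)$. Thus
\begin{equation}\label{lin}
F_L^\theta*\Theta_\lambda(t)=G_t\big(-\lambda\zeta\cdot V(t)\big)+O(1/R),\qquad G_t(x)=F_L^{\theta_0}*\Theta_\lambda\Big(t+\frac x\lambda\Big).
\end{equation}
The functions $G_t$ are $O(1)$ and have spectrum in $[1,1+1/K]$.

\medskip\noindent\emph{Large values.} We apply Proposition \ref{tree} to $\gamma(t)=(t,V(t))\in\R^k$, to $B=[-2R,2R]^{k+1}$, and to
\[
\Phi(\xi_0,\xi_1,\xi'')=\int G_t\big(\xi_0+\xi_1t+\xi''\cdot V(t)\big)\,d\nu'(t).
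\]
The normalizations required there hold up to constant factors. For a $K$-adic interval $I$ define $S_I(x,x')=|I|\,(x,\ x\mathbf v_I+x')$. By \eqref{selfsim},
\[
\gamma(t_I+|I|z)-\gamma(t_I)=S_I\big(z,V_{y_I}(z)\big),\qquad y_I=(c_{\theta_0})_I .
\]
Let $Q_I=S_I[-\varrho,\varrho]^k$, where $\varrho$ is a large constant multiple of $K^{-1}\log K$. Conditions (i) and (ii) follow from \eqref{modulus}. Condition (iii) holds because $\|S_I^{-1}\|\ll|I|^{-1}\log R\leqslant R/(K\log R)$, while the vectors in (iii) are $O(1/R)$.

For low $I$, Lemma \ref{decay} gives $v_I\leqslant C(\tau,Y')\varrho^k$. Choose $\tau$ with $k\log C_k\leqslant\eta\log(1/\tau)$, where $C_k$ is the constant in the definition of $\rho_I$. Put $p=k\log K/\log(1/\tau)$. Then $\tau^p=K^{-k}$ and $C_k^p\leqslant K^\eta$. For $K$ large in terms of $\tau$ and $Y'$, we have $p\geqslant2$ and $\rho_I\leqslant K^{-k+2\eta}$ for all low $I$.

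Each point in the support of $\nu'$ lies in at least $(1-\eta)M$ low intervals of level less than $M$. Hence
\[
\int_B|\Phi|^p\ll R^{k+1}K^{-(k-2\eta)(1-\eta)M}\ll R^{1+O(\eta)},
\]
where the constant in $O(\eta)$ depends only on $D$.

The function $\Phi$ is $O(1)$-Lipschitz. So the set of $\xi''\in[-R,R]^D$ with $|\Phi(0,0,\xi'')|>(\log L)^{-2}$ has measure $\ll(\log L)^{2p+4}R^{1+O(\eta)}$. By \eqref{lin}, the inequality \eqref{oneband} therefore holds on a proportion $\ll R^{1-D+O(\eta)}$ of each small cube. Summing over the small cubes, the kernels and the cubes of side $R^{-2}$ completes the proof.
\end{proof}

\subsection{Main result}

An orbit may follow a short closed horocycle for a very long time $T$. The number of essentially different starting points, which is a power of $T$, is then far too large for Proposition \ref{closed}. The next two lemmas use the arithmetic of polynomials to reduce this number to a power of the length of the horocycle. Put
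\[
a=\frac1{d\,2^{d+3}},\qquad E=(d+1)^2 .
\]

\begin{lem}\label{spread}
Let $1\leqslant j\leqslant d$, and let $q$ be a real $C^j$ function with $|q^{(j)}|\asymp\sigma\leqslant L^{-1/(2d)}$ on an interval of length $H$. Assume that $\sigma H\gg1$ if $j=1$, and that $\sigma\gg H^{-3/2}$ if $j\geqslant2$. Then, for large $L$, the uniform measure on the values $q(n)\bmod1$ at the integers of the interval is $(L^a,O(1))$-spread.
\end{lem}

\begin{proof}
If $j=1$, then $q$ is monotone and goes $O(\sigma H)$ times around the circle. Each turn puts $O(L^{-a}/\sigma)$ points into a given arc of length $L^{-a}$.

Let $j\geqslant2$ and $J=2^{j-1}$. The assumptions give $H\gg L^{1/(3d)}$. For $1\leqslant l\leqslant L^{1/(4d)}$, Fact \ref{vdc} yields
\[
\frac1H\Big|\sum_ne(lq(n))\Big|\ll(l\sigma)^{1/(2J)}+H^{-1/(2J)}\ll L^{-1/(8dJ)}\leqslant L^{-2a}.
\]
By the Erd\H{o}s--Tur\'an inequality \cite{Mo} the discrepancy is $O(L^{-a})$.
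\end{proof}

Consider an integer $H\leqslant L^E$ and a quotient $r$ of two real polynomials of degree at most $d$. Assume that for the integers $0\leqslant n<H$ the denominator does not vanish and $|r(n)|\leqslant L^E$. Let $\mathcal M_L$ be the set of all uniform measures on sequences
\[
\left(L^{-2}\lfloor L^2r(n)\rfloor\bmod1\right)_{0\leqslant n<H}
\]
obtained in this way.

\begin{lem}\label{count}
We have $|\mathcal M_L|\ll L^{6(d+1)^3-2}$.
\end{lem}

\begin{proof}
Write $r=P_1/P_2$. For fixed $H$, the sequence is determined by the signs of $P_2(n)$ and of $P_1(n)-lL^{-2}P_2(n)$, for $0\leqslant n<H$ and integers $|l|\leqslant L^{E+2}+1$. These are $O(L^{2E+2})$ linear forms in the $2d+2$ coefficients. Any $n'$ linear forms on $\R^{2d+2}$ have $O(n'^{\,2d+2})$ sign patterns. So $|\mathcal M_L|\ll L^{E+(2E+2)(2d+2)}$, and this exponent is at most $6(d+1)^3-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{horo}]
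The assumption on $D$ is inherited by smaller degrees, so we may consider polynomials of degree exactly $d$. It implies $a(D-1)\geqslant6(d+1)^3$. By Proposition \ref{closed} and Lemma \ref{count}, the measures of the exceptional sets are summable over all integers $L$ and all $(L^a,C_0)$-spread $\nu\in\mathcal M_L$. By Fact \ref{strom}, $\Pi_{L^{1/3}}F_L^\theta$ tends uniformly to $\int\psi^\theta d\mu$ for each $\theta$.

The Borel--Cantelli lemma now shows that almost every $\theta$ has the following property. For each cusp, each $C_0$, and each $\psi$ in a fixed countable dense family,
\begin{equation}\label{good}
\max\Big\{\Big|\int F_L^\theta\,d\nu-\int\psi^\theta d\mu\Big|:\ \nu\in\mathcal M_L\text{ is }(L^a,C_0)\text{-spread}\Big\}\longrightarrow0\qquad(L\to\infty).
\end{equation}
Fix such a $\theta$. The functions $\psi^\theta$ are dense in $C_c(\Gamma_\theta\backslash G)$. Fix one of them, a non-periodic point $x$, and a polynomial $P$ with leading coefficient $\alpha$. It is enough to show that every sequence of $N$'s tending to infinity has a subsequence along which the averages converge to $\int\psi^\theta d\mu$.

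\medskip\noindent\emph{Coordinates at a cusp.} Put $T=|\alpha|N^d$. Choose a cusp and a M\"obius map $\mathfrak m$ with $x=\Gamma_\theta c_\theta\mathfrak m$ and $\im\mathfrak m(iT)=\hgt(xb(0,T))$. Let $(u,v)$ be the bottom row of $\mathfrak m$, and put
\[
L_N=u^2T^2+v^2=\frac T{\hgt(xb(0,T))}\ll T .
\]
The possible bottom rows form a discrete subset of $\R^2$, and none has $u=0$ because $x$ is not periodic. Hence $L_N\to\infty$. Write $(uT,v)=\sqrt{L_N}(\cos\phi_N,\sin\phi_N)$. Passing to a subsequence, we may assume that the cusp is fixed and that $\phi_N\to\phi$.

Let $q(n)=\mathfrak m(P(n))$. The polynomials $p_N(z)=P(Nz)/T$ converge to $\pm z^d$, and
\[
q'(Nz)=\frac T{NL_N}\cdot\frac{p_N'(z)}{(p_N(z)\cos\phi_N+\sin\phi_N)^2}.
\]
The last fraction converges to $\pm dz^{d-1}(\pm z^d\cos\phi+\sin\phi)^{-2}$. This rational function either is a non-zero multiple of $z^{d-1}$, or is non-zero and vanishes at infinity. So none of its derivatives of order less than $d$ vanishes identically.

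Let $\eps>0$. Choose finitely many disjoint closed intervals in $(0,1]$, of total length at least $1-\eps$, which avoid the poles of this function and the zeros of those derivatives. Choose them so short that the denominator varies by a factor at most $1+\eps$ on each. Fix one of these intervals and let $\mathcal N$ be its dilate by $N$. Constants may now depend on the interval, on $x$ and on $P$, but not on $N$. For large $N$ there is an integer $L\asymp L_N$ such that on $\mathcal N$ we have $\mathfrak m'(P(n))=(1+O(\eps))/L$, with an absolute constant, and
\begin{equation}\label{derivs}
|q^{(j)}|\asymp\frac{N^{d-j}}L\quad(1\leqslant j\leqslant d),\qquad|q^{(d+1)}|\ll\frac1{NL}.
\end{equation}

For $t=P(n)$ we have the identity
\[
\mathfrak m(t+z)=\mathfrak m(t)+\mathfrak m'(t)\frac z{1+\varsigma z},\qquad\varsigma=\frac u{ut+v},
\]
and $\varsigma=O(1/T)$ for $n\in\mathcal N$. So $\mathfrak mu_{P(n)}$ is within $O(1/T)$ of $b(q(n),\mathfrak m'(P(n)))$, and
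\begin{equation}\label{reduce}
\psi^\theta\left(xu_{P(n)}\right)=F_L^\theta(q(n))+O_\psi(\eps)+o(1).
\end{equation}
It remains to show that the average of $F_L^\theta(q(n))$ over the integers of $\mathcal N$ is $\int\psi^\theta d\mu+o(1)$. Changing the points $q(n)$ by $O(L^{-2})$ changes this average by $O(1/L)$, and changes the spreading constant by a bounded factor. We split into two cases.

\begin{enumerate}
\item ($N<L^{d+2}$) Let $j\leqslant d$ be minimal with $\sigma:=N^{d-j}/L\leqslant L^{-1/(2d)}$. Recall that $L\ll N^d$. If $j=1$, then $\sigma N\gg1$. If $j\geqslant2$, then $\sigma>N^{-1}L^{-1/(2d)}\gg N^{-3/2}$. By \eqref{derivs} and Lemma \ref{spread}, the values of $q$ on $\mathcal N$ are $(L^a,O(1))$-spread.

The function $q$ is a quotient of polynomials of degree at most $d$. It varies by $O(N^d)=o(L^E)$ on $\mathcal N$, and $N\leqslant L^E$. After shifting the variable, subtracting an integer and rounding, its values therefore define an element of $\mathcal M_L$. Now \eqref{good} applies.

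\item ($N\geqslant L^{d+2}$) Split $\mathcal N$ into blocks of $L$ consecutive integers, discarding $O(L)=o(N)$ of them. On each block the values of $q$ are $(L^a,O(1))$-spread, by Lemma \ref{spread} with $j=d$ and $\sigma=1/L$.

By \eqref{derivs}, on each block $q$ differs from its Taylor polynomial of degree $d$ at the first point by $O(L^d/N)=O(L^{-2})$. Reduce the coefficients of this polynomial modulo $1$. This does not change its values at integers modulo $1$, and it makes them $O(L^d)$. After rounding, each block therefore gives an element of $\mathcal M_L$, and \eqref{good} applies to all the blocks uniformly.
\end{enumerate}

Summing \eqref{reduce} over the chosen intervals, we see that along our subsequence the full average is $\int\psi^\theta d\mu+O_\psi(\eps)+o(1)$. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\subsection{A counterexample}

\begin{proof}[Proof of Theorem \ref{counter}]
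Let $k(n)$ be maximal with $k(n)!\leqslant\omega(n)$, and let $a_n$ be the largest multiple of $k(n)!$ not exceeding $n^2$. Then $|a_n-n^2|\leqslant\omega(n)$, and each positive integer divides $a_n$ for all large $n$.

Let $\Gamma$ be any non-uniform lattice. If $x$ is periodic with integer period, then $xu_{a_n}=x$ for all large $n$. Such points are dense by Fact \ref{strom}. So for each $j$ the open set
\[
\Big\{x:\ \frac1N\sum_{n<N}\min\big(1,\operatorname{dist}(xu_{a_n},x)\big)<\frac1j\ \text{ for some }N\geqslant j\Big\}
\]
is dense. For $x$ in the intersection of these sets, the Dirac mass at $x$ is a limit point of the empirical measures of the $(a_n)$-orbit. The periodic points form a countable union of compact nowhere dense sets, so removing them leaves a dense $G_\delta$ set.
\end{proof}

\end{document}
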